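\documentclass[reqno]{amsart}

\usepackage{a4wide}
\usepackage{mathrsfs}
\usepackage{mathtools}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\D}{{\rm D}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\X}{{\rm X}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Riem}{{\rm R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\up}{^{\uparrow}}
\newcommand{\VH}[1]{\|{\bf D}#1\|_{\rm H}}
\newcommand{\VW}[1]{\|{\bf D}#1\|_{\rm W}}
\newcommand{\fr}{\penalty-20\null\hfill\(\blacksquare\)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
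\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[BV functions and cylinder functions on path and loop spaces]{Functions of bounded variation and cylinder functions \\ on Riemannian path and loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
On the path space and on the loop space of a compact Riemannian manifold, equipped with the Wiener measure,
we compare two notions of function of bounded variation. The space \({\rm BV}_{\rm H}\) is obtained by approximation
with cylinder functions, the space \({\rm BV}_{\rm W}\) by integration by parts against cylinder vector fields.
We prove that the two total variations are equal. We also prove the Meyers--Serrin identity
\({\rm H}^{1,p}={\rm W}^{1,p}\) for every \(p\in(1,\infty)\), together with its counterpart for \(p=1\).
The case \(p=2\) solves the Markov uniqueness problem on these spaces: the Ornstein--Uhlenbeck operator, defined on cylinder
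functions, has exactly one self-adjoint extension that generates a sub-Markovian semigroup.
No assumption on the curvature or on the holonomy of the manifold is made.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{General overview}
A function of bounded variation can be described as a limit of regular functions with bounded energy, or as a function
that can be integrated by parts against regular vector fields. In Euclidean spaces the two descriptions agree, as they do for Sobolev
functions by the theorem of Meyers and Serrin \cite{MS}. On metric measure spaces, the first description goes back to
Miranda Jr.\ \cite{Mir} and the second one to Di Marino \cite{DiM}, who used derivations as vector fields.
Pasqualetto and Sodini \cite{PS} showed that, on a complete space, the approximating functions can be taken in any \emph{good algebra}.
This covers the cylinder functions on Banach and Wasserstein spaces, and so makes available a concrete class of functions
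with an explicit differential.
\medskip

In these results the integration-by-parts formula is required to hold for \emph{all} derivations with divergence. That class
is defined by duality, and convex analysis shows that it is large enough to detect approximability. On a given infinite-dimensional
space, however, one can usually compute the divergence of only a few vector fields, which are built from the cylinder functions
themselves. To obtain a criterion that can be checked, one needs to know that these fields suffice.
\medskip

The classical test case for this question is the space of continuous paths in a compact Riemannian manifold, with
the Wiener measure and the gradient given by stochastic parallel transport \cite{Bis,Dri92}. For \(p=2\), the question is equivalent
to the \emph{Markov uniqueness} of the Ornstein--Uhlenbeck operator of Driver and R\"ockner \cite{DR}: does this operator, given only
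on cylinder functions, determine a symmetric Markov process? The problem is discussed in \cite{Ebe,EL06,EL06b,EL07} and, to the best
of our knowledge, it has remained open for general manifolds. In this paper we give a positive answer on both path and loop spaces,
for all Sobolev exponents and for BV functions.

\subsection{Contents of the paper}
Let \(M\) be a compact Riemannian manifold. Let \(\mm\) be the law of the Brownian motion on \(M\), or the law of a Brownian bridge.
We denote by \(\mathscr A\) the algebra of smooth cylinder functions, by \(\D\) the gradient, which takes values in the
Cameron--Martin space \(\HH\), and by \(\delta\) its formal adjoint. We consider:
\begin{itemize}
\item The space \({\rm H}^{1,p}\), which is the closure of \(\mathscr A\) in the Sobolev norm, and the space \({\rm BV}_{\rm H}\),
whose total variation \(\VH{f}\) is the \(L^1\)-relaxation of \(\int|\D F|\,\d\mm\) from \(\mathscr A\); see Definitions \ref{def:H} and \ref{def:BVH}.
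\item The space \({\rm W}^{1,p}\), defined by integration by parts against the fields \(G\,\D F\) with \(F,G\in\mathscr A\),
and the space \({\rm BV}_{\rm W}\), whose total variation is
\[
\VW{f}=\sup\bigg\{\int f\,\delta Z\,\d\mm\;\bigg|\;Z\text{ cylinder vector field, }|Z|\leq 1\bigg\};
\]
see Definitions \ref{def:W} and \ref{def:BVW}. Since \(\delta Z\) is unbounded, here we ask that \(f\) belongs to
\(L^{1+}\coloneqq\bigcup_{s>1}L^s(\mm)\).
\end{itemize}
Our main results are the following:
\begin{itemize}
\item In Theorem \ref{thm:Sobolev} we prove that
\[
{\rm H}^{1,p}={\rm W}^{1,p}\quad\text{ for every }p\in(1,\infty),
\]
and that \({\rm H}^{1,1}\cap L^{1+}={\rm W}^{1,1}\).
\item In Theorem \ref{thm:BV} we prove that
\[
\VH{f}=\VW{f}\quad\text{ for every }f\in L^{1+}.
\]
For an arbitrary \(f\in L^1(\mm)\), the quantity \(\VH{f}\) is the limit of the \({\rm W}\)-variations of the truncations of \(f\).
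\item In Corollary \ref{cor:Markov} we deduce that \(-\delta\D\) is Markov unique on \(\mathscr A\). In Corollary \ref{cor:fields}
we deduce that every \(L^q\) vector field with divergence in \(L^q\) can be approximated, together with its divergence, by sums of fields \(G\,\D F\).
\end{itemize}
We approximate \(f\) by conditioning on the positions of the path at the times of a partition with \(n\) intervals.
To differentiate the conditional expectation, we lift vector fields from the finite-dimensional manifold of these positions to the path space.
Curvature creates two errors, because the positions determine neither the parallel transport nor the divergence of the lift.
Neither error tends to zero. However, each is a sum of about \(n\) conditionally independent terms of size \(n^{-1/2}\)
(in the Cameron--Martin norm for the first one), so both stay bounded. This is enough for the Sobolev spaces. The equality of the total
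variations needs two further facts: the error in the lift tends to zero \emph{weakly} in \(\HH\), and a function of bounded variation hardly sees
weakly small vector fields (Lemma \ref{lem:tight}).

\subsection{Motivations and comparison with the previous literature}
The formulation of the problem, as a comparison between \({\rm BV}_{\rm H}\) and \({\rm BV}_{\rm W}\) for a prescribed algebra, is
taken from \cite{PS}. Sobolev analogues of that work are in \cite{Sav,FSS}, and further equivalence theorems on metric measure spaces are in
\cite{ADM,AILP,APS}. These results do not apply here: the norm of the path space gradient is not the slope for the uniform distance, and
they do not restrict the class of derivations. The works closest to ours are the following.
\begin{itemize}
\item On the flat Wiener space, the identity \({\rm H}={\rm W}\) is classical \cite{Sug}, and the BV theory is developed in \cite{FH,AMMP}.
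There, conditional expectations commute with derivatives in the retained directions. Uniqueness results for path and loop \emph{groups}, with
a flat invariant connection, are in \cite{Aco,Aid}.
\item The link between Markov uniqueness and \({\rm H}^{1,2}={\rm W}^{1,2}\) is due to Takeda \cite{Tak} and, in great generality, to Eberle \cite{Ebe}.
The idea of conditioning on finitely many coordinates, and of estimating the fluctuation of the logarithmic derivative, comes from
R\"ockner--Zhang \cite{RZ} and \cite{Ebe}. What is new here is a dimension-free estimate of this kind in the presence of holonomy,
its combination with the cut-off of Lemma \ref{lem:cutoff}, and the sharp argument for BV functions.
\item Elworthy and Li \cite{EL06,EL06b,EL07} characterised weak Sobolev spaces on path space by means of It\^o maps, and reduced
Markov uniqueness to a property of these maps. We do not use It\^o maps. Finite-dimensional approximations of the geometry of path
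space were studied, for other purposes, in \cite{AD,CZ}.
\end{itemize}
Beyond standard stochastic calculus, we only use the integration-by-parts formula of Bismut and Driver and basic bounds for the
Brownian bridge, all recalled in Section \ref{s:prelim}. We do not treat non-compact manifolds, nor the stronger property of essential self-adjointness.

\section{Preliminaries}\label{s:prelim}
We fix a compact connected Riemannian manifold \(M\) of dimension \(d\), without boundary and isometrically embedded in \(\R^\ell\),
and two points \(o,o'\in M\). Constants denoted by \(C\) depend only on these data and on their subscripts.
We write \(q'\) for the conjugate exponent of \(q\). For a matrix \(A\), we write \(A^*\) for its transpose and \(|A|\) for its
Hilbert--Schmidt norm. We fix bounded smooth \textbf{truncations} \(\psi_j\colon\R\to\R\), with \(0\leq\psi_j'\leq 1\) and \(\psi_j(t)=t\) for \(|t|\leq j\).
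We will use Burkholder's inequality for martingale differences \(X_i\) in the form
\begin{equation}\label{eq:Burk}
\Big\|\sum_iX_i\Big\|_{L^q}\leq C_q\Big(\sum_i\|X_i\|_{L^q}^2\Big)^{1/2}\quad\text{ for every }q\in[2,\infty).
\end{equation}

\subsection{Wiener measures}
Let \(\X\coloneqq\{\gamma\in C([0,1];M):\gamma_0=o\}\), with its natural filtration \((\mathcal F_t)_t\). Let \(\ww\) be the law
of the Brownian motion with generator \(\frac12\Delta\), and let \({\sf p}_t\) be the heat kernel. We treat two cases at once:
\begin{itemize}
\item The \textbf{free case}: \(\mm\coloneqq\ww\), \(I\coloneqq(0,1]\), \(\kappa\coloneqq 0\) and \(\omega(t)\coloneqq 1\).
\item The \textbf{pinned case}: \(\mm\) is the law of the Brownian bridge from \(o\) to \(o'\), \(I\coloneqq(0,1)\),
\(\kappa\coloneqq 1\) and \(\omega(t)\coloneqq(1-t)^{-1/4}\). The loop space corresponds to \(o'=o\).
\end{itemize}
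We write \(\E\), \(L^q\) and \(\|\cdot\|_q\) for the expectation, the Lebesgue spaces and their norms with respect to \(\mm\).
In both cases, conditionally on the positions at finitely many times, the pieces of the path between these times are independent.

Let \(\Pi(x)\) be the orthogonal projection of \(\R^\ell\) onto \(T_xM\). A \textbf{frame} at \(x\) is an \(\ell\times d\) matrix \(u\) with
\(u^*u={\rm Id}\) and \(uu^*=\Pi(x)\). The pairs \((x,u)\) form the compact frame bundle \({\rm O}(M)\). We fix a frame \(u_0\) at \(o\),
and we denote by \(u_t\) its stochastic parallel transport along \(\gamma\). The \textbf{anti-development} \(b_t\coloneqq\int_0^tu_s^*\circ\d\gamma_s\)
is a standard Brownian motion in \(\R^d\) under \(\ww\).

We recall the following facts about the pinned case \cite{Dri94}, \cite[Chapter 5]{Hsu}. For \(t<1\), on \(\mathcal F_t\) we have
\(\mm=\varrho_t\ww\), where \(\varrho_t\coloneqq{\sf p}_{1-t}(\gamma_t,o')/{\sf p}_1(o,o')\leq C(1-t)^{-d/2}\). Moreover,
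\begin{equation}\label{eq:drift}
b_t=\beta_t+\int_0^t\vartheta_s\,\d s,\qquad\vartheta_s\coloneqq u_s^*\nabla\log{\sf p}_{1-s}(\cdot,o')(\gamma_s),\qquad
\|\vartheta_s\|_q\leq\frac{C_q}{\sqrt{1-s}}
\end{equation}
for every \(q<\infty\), where \(\beta\) is a Brownian motion under \(\mm\). Since \(\int\varrho_t\,\d\ww=1\), we have
\(\|\varrho_t\|_{L^{(2d)'}(\ww)}\leq(\sup\varrho_t)^{1/(2d)}\leq C\omega(t)\). Hence H\"older's inequality gives, in both cases,
\begin{equation}\label{eq:transfer}
\|G\|_q\leq C\omega(t)\|G\|_{L^{2dq}(\ww)}\quad\text{ for every }t\in I\text{ and every }\mathcal F_t\text{-measurable }G.
\end{equation}

\subsection{Gradient and divergence}
Let \(\HH_0\) be the Hilbert space of all \(h\in W^{1,2}([0,1];\R^d)\) with \(h_0=0\), with norm \(|h|\coloneqq\|\dot h\|_{L^2(0,1)}\).
We put \(\HH\coloneqq\HH_0\) in the free case and \(\HH\coloneqq\{h\in\HH_0:h_1=0\}\) in the pinned case. The orthogonal projection
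\(\pi\colon\HH_0\to\HH\) is given by \((\pi h)_t=h_t-\kappa th_1\). Let \(\HH_{\rm pl}\subseteq\HH\) be the dense subspace of piecewise linear paths.
It is spanned by the paths \(k_{t,a}\coloneqq\pi((t\wedge\cdot)e_a)\), where \(t\in I\) and \(e_1,\ldots,e_d\) is the standard basis of \(\R^d\).

\begin{definition}[Cylinder functions and frame functionals]
The algebra \(\mathscr A\) of \textbf{cylinder functions} consists of the functions \(\varphi(\gamma_{s_1},\ldots,\gamma_{s_k})\), with
\(s_1,\ldots,s_k\in I\) and \(\varphi\in C^\infty(M^k)\). The algebra \(\mathscr B\supseteq\mathscr A\) of \textbf{frame functionals}
consists of the functions \(\varphi\big((\gamma_{s_1},u_{s_1}),\ldots,(\gamma_{s_k},u_{s_k})\big)\), with \(s_1,\ldots,s_k\in I\) and
\(\varphi\in C^\infty({\rm O}(M)^k)\).
\end{definition}

Let \(\Riem_t\) and \(\Ric_t\) be the curvature tensor and the Ricci tensor at \(\gamma_t\), read in the frame \(u_t\), with the convention
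\(\Ric_t\,v=\sum_a\Riem_t(v,e_a)e_a\). Given \(h\in\HH_{\rm pl}\), we set
\[
Q_t(h)\coloneqq\int_0^t\Riem_s(\circ\d b_s,h_s),\qquad\delta h\coloneqq\int_0^1\Big\la\dot h_s+\frac12\Ric_sh_s,\d b_s\Big\ra.
\]
Then \(\delta h\in L^q\) for every \(q<\infty\), by \eqref{eq:drift} in the pinned case. For \(F\in\mathscr B\), we define \(\D_hF\) by the chain rule,
declaring that \(\D_h(\gamma_t,u_t)\) is the tangent vector to \({\rm O}(M)\) whose horizontal part is the lift of \(u_th_t\) and whose
vertical part is \(u_tQ_t(h)\).

\begin{theorem}[Integration by parts \cite{Bis,Dri92,Dri94,Hsu95}]\label{thm:ibp}
It holds that
\[
\E[\D_hF]=\E[F\,\delta h]\quad\text{ for every }F\in\mathscr B\text{ and }h\in\HH_{\rm pl}.
\]
\end{theorem}

In the free case, \(\D_h\) is the derivative along the quasi-invariant flow generated by \(h\), and \(\delta h\) is the derivative of its density;
see also \cite[Chapter 8]{Hsu} and \cite{CM}. The pinned case follows by applying the free formula to \(F\varrho_t\). This gives
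\(\E[\D_hF]=\E\big[F\big(\int_0^t\la\dot h+\frac12\Ric\,h,\d b\ra-\la\vartheta_t,h_t\ra\big)\big]\) for \(t\) close to \(1\), and
one lets \(t\to 1\) using \eqref{eq:drift}.
\medskip

The \textbf{gradient} \(\D F\colon\X\to\HH\) is defined by \(\la\D F,h\ra=\D_hF\). It is bounded if \(F\in\mathscr A\). Writing
\(Q_t(h)=\int_0^t\big(\int_s^t\Riem_r(\circ\d b_r,\cdot)\big)\dot h_s\,\d s\) and using \eqref{eq:transfer}, we see that
\begin{equation}\label{eq:Du}
\|\D u_t\|_q\leq C_q\,\omega(t)\quad\text{ for every }t\in I\text{ and }q<\infty.
\end{equation}
For a finite sum \(Z=\sum_aG_ah_a\), with \(G_a\in\mathscr B\) and \(h_a\in\HH_{\rm pl}\), we put
\begin{equation}\label{eq:def_delta}
\delta Z\coloneqq\sum_a\big(G_a\,\delta h_a-\la\D G_a,h_a\ra\big)\in\bigcap_{q<\infty}L^q.
\end{equation}
Theorem \ref{thm:ibp} and the Leibniz rule give
\begin{equation}\label{eq:ibp}
\E\la\D F,Z\ra=\E[F\,\delta Z]\quad\text{ for every }F\in\mathscr B.
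\end{equation}
As \(\mathscr A\) is dense in \(L^2\), the function \(\delta Z\) depends only on \(Z\). Denoting components in \(\R^\ell\) by \(\alpha\), we have
\begin{equation}\label{eq:change}
\D\gamma_t^\alpha=\sum_a(u_te_a)^\alpha\,k_{t,a},\qquad k_{t,a}=\sum_\alpha(u_te_a)^\alpha\,\D\gamma_t^\alpha.
\end{equation}
In particular, \(\delta(G\,\D F)\) is defined for all \(F,G\in\mathscr A\). The \textbf{Ornstein--Uhlenbeck operator} is
\({\rm L}F\coloneqq-\delta\D F\), for \(F\in\mathscr A\). It satisfies
\begin{equation}\label{eq:L}
\delta(G\,\D F)=-G\,{\rm L}F-\la\D G,\D F\ra,\qquad{\rm L}(FG)=F\,{\rm L}G+G\,{\rm L}F+2\la\D F,\D G\ra.
\end{equation}

\section{\texorpdfstring{\(\rm BV\)}{BV} and Sobolev spaces on path space}
\subsection{The spaces \texorpdfstring{\({\rm H}^{1,p}\) and \({\rm BV}_{\rm H}\)}{H1p and BVH}}
The operator \(\D\), with domain \(\mathscr A\), is closable in \(L^p\) for every \(p\in[1,\infty)\). Indeed, if \(F_k\to 0\) and \(\D F_k\to g\)
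in \(L^p\), then \(\psi_1(F_k)\to 0\) in \(L^2\) and \(\D\psi_1(F_k)\to g\) in \(L^1\), so that \eqref{eq:ibp} gives \(g=0\).

\begin{definition}[Sobolev space via approximation]\label{def:H}
Let \(p\in[1,\infty)\). We define \({\rm H}^{1,p}\) as the domain of the closure of \((\D,\mathscr A)\) in \(L^p\), which we still denote by \(\D\).
We also set \(\DD\coloneqq\bigcap_{q<\infty}{\rm H}^{1,q}\).
\end{definition}

The chain rule holds in \({\rm H}^{1,p}\) for smooth functions with bounded derivatives, and \(\DD\) is an algebra.

\begin{definition}[BV space via relaxation]\label{def:BVH}
Given \(f\in L^1\), we set
\[
\VH{f}\coloneqq\inf\Big\{\liminf_{k\to\infty}\E|\D F_k|\;\Big|\;(F_k)_k\subseteq\mathscr A,\ F_k\to f\text{ in }L^1\Big\}.
\]
We define \({\rm BV}_{\rm H}\) as the space of all \(f\in L^1\) such that \(\VH{f}<+\infty\).
\end{definition}

\subsection{The spaces \texorpdfstring{\({\rm W}^{1,p}\) and \({\rm BV}_{\rm W}\)}{W1p and BVW}}
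We consider two classes of bounded vector fields:
\[
\mathscr V_\nabla\coloneqq{\rm span}\{G\,\D F\;|\;F,G\in\mathscr A\},\qquad
\mathscr V_{\rm cyl}\coloneqq{\rm span}\{Gh\;|\;G\in\mathscr A,\,h\in\HH_{\rm pl}\}.
\]
We call the elements of \(\mathscr V_{\rm cyl}\) \textbf{cylinder vector fields}.

\begin{definition}[Sobolev space via integration by parts]\label{def:W}
We say that \(f\in L^{1+}\) has \textbf{weak gradient} \(\nabla f\in L^1(\mm;\HH)\) if
\begin{equation}\label{eq:weak}
\E[f\,\delta Z]=\E\la\nabla f,Z\ra\quad\text{ for every }Z\in\mathscr V_\nabla.
\end{equation}
For \(p\in[1,\infty)\), we define \({\rm W}^{1,p}\) as the space of all \(f\in L^p\cap L^{1+}\) having a weak gradient in \(L^p(\mm;\HH)\).
\end{definition}

The weak gradient is unique: \eqref{eq:weak} determines \(\la\nabla f,\D F\ra\) for all \(F\in\mathscr A\), and thus \(\nabla f\) by \eqref{eq:change}.

\begin{definition}[BV space via integration by parts]\label{def:BVW}
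Given \(f\in L^{1+}\), we set
\[
\VW{f}\coloneqq\sup\big\{\E[f\,\delta Z]\;\big|\;Z\in\mathscr V_{\rm cyl},\ |Z|\leq 1\big\}.
\]
We define \({\rm BV}_{\rm W}\) as the space of all \(f\in L^{1+}\) such that \(\VW{f}<+\infty\).
\end{definition}

\begin{remark}\label{rmk:easy}{\rm
Let \(F_k\in\mathscr A\) converge to \(f\) in \(L^1\). Then \(\psi_j(F_k)\to\psi_j(f)\) in \(L^2\) for each \(j\). Applying \eqref{eq:ibp} to \(\psi_j(F_k)\), we get
\begin{equation}\label{eq:easy}
\VW{\psi_j(f)}\leq\VH{f}\quad\text{ for every }f\in L^1.
\end{equation}
In the same way, if \(f\in{\rm H}^{1,1}\), then \(\psi_j(f)\) has weak gradient \(\psi_j'(f)\D f\). When \(f\in L^{1+}\) we can let \(j\to\infty\).
This gives \(\VW{f}\leq\VH{f}\), as well as \({\rm H}^{1,p}\cap L^{1+}\subseteq{\rm W}^{1,p}\) with \(\nabla f=\D f\).
\fr}\end{remark}

\section{Finite-dimensional projections}
\subsection{Lifts of vector fields}
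Let \(n\geq 2\) be a power of \(2\). We set
\[
\tau\coloneqq 1/n,\qquad t_i\coloneqq i\tau,\qquad N\coloneqq n-\kappa,\qquad u_i\coloneqq u_{t_i}.
\]
Thus \(t_1,\ldots,t_N\) are the times of the partition that lie in \(I\). Note that
\begin{equation}\label{eq:omega}
\omega(t_i)\leq\tau^{-1/4}\quad\text{ for }i\leq N,\qquad\sum_{i=1}^N\tau\,\omega(t_i)^2\leq 2.
\end{equation}
The law \(\mm_n\) of \((\gamma_{t_1},\ldots,\gamma_{t_N})\) has a smooth positive density on \(M^N\). We denote by \(\E_n\) the conditional expectation
given this vector, and we regard functions on \(M^N\) as functions on \(\X\). By martingale convergence, \(\E_nf\to f\) in \(L^s\) whenever \(f\in L^s\) and \(s<\infty\).
For \(i=1,\ldots,N\), let
\[
U_i\coloneqq u_iu_{i-1}^*,\qquad T_i\coloneqq\E_nU_i,\qquad\eps_i\coloneqq U_i-T_i,\qquad K\coloneqq\frac1\tau\sum_{i=1}^N|\eps_i|^2.
\]
The matrix \(U_i\) is the parallel transport along \(\gamma|_{[t_{i-1},t_i]}\), and it depends only on this piece of the path. Its conditional mean \(T_i\)
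takes values in \(T_{\gamma_{t_i}}M\) and has operator norm at most \(1\). By conditional independence,
\begin{equation}\label{eq:mart}
\E[\eps_i\,|\,\mathcal G_{i-1}]=0,\quad\text{ where }\mathcal G_i\coloneqq\mathcal F_{t_i}\vee\sigma(\gamma_{t_1},\ldots,\gamma_{t_N}).
\end{equation}

Let \(V=(V_1,\ldots,V_N)\) be a tangent vector to \(M^N\), and put \(V_0\coloneqq 0\). We define
\[
|V|_n^2\coloneqq\frac1\tau\sum_{i=1}^N|V_i-T_iV_{i-1}|^2+\frac\kappa\tau|V_N|^2.
\]
For fixed \(n\), this is a measurable Riemannian metric on \(M^N\), uniformly equivalent to the product metric. We use the same symbol for the dual norm.
The \textbf{lift} of \(V\) is
\[
V\up\coloneqq\sum_{i=1}^N\phi_i\,u_i^*V_i\in\HH_{\rm pl},\quad\text{ where }\phi_i(t)\coloneqq\big(1-|t-t_i|/\tau\big)^+.
\]
Since \(u_i^*U_i=u_{i-1}^*\), we have that
\[
|V\up|^2=\frac1\tau\sum_{i=1}^N|V_i-U_iV_{i-1}|^2+\frac\kappa\tau|V_N|^2.
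\]
The matrices \(T_i\) and \(U_i\) are contractions, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:sup}
\max_i|V_i|\leq\min\{|V|_n,|V\up|\}.
\end{equation}
The triangle inequality then yields
\begin{equation}\label{eq:compare}
|V\up|\leq(1+\sqrt K)|V|_n,\qquad|V|_n\leq(1+\sqrt K)|V\up|.
\end{equation}
If \(g\in C^\infty(M^N)\), then \(\la\D g,V\up\ra=\d g(V)\). Moreover, \(\D g\) is itself a lift, because it is linear on each interval of the partition. Therefore
\begin{equation}\label{eq:dual}
|\D g|=\sup_{|V\up|\leq 1}\d g(V)\leq(1+\sqrt K)|\d g|_n.
\end{equation}

If \(V\) is a smooth vector field on \(M^N\), then \(V\up\) has coefficients in \(\mathscr B\), so \(\delta V\up\) is defined.
Let \(\delta_nV\) be the function on \(M^N\) such that \(\int\d g(V)\,\d\mm_n=\int g\,\delta_nV\,\d\mm_n\) for all smooth \(g\). By \eqref{eq:ibp},
\begin{equation}\label{eq:proj}
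\E_n\delta V\up=\delta_nV.
\end{equation}

\begin{remark}\label{rmk:finite_dim}{\rm
Assume that \(g,\rho\in L^p(\mm_n)\), with \(p\in[1,\infty)\), satisfy \(|\int g\,\delta_nV\,\d\mm_n|\leq\int|V|_n\,\rho\,\d\mm_n\) for all smooth \(V\).
Then \(g\) belongs to the usual Sobolev space \(W^{1,p}(M^N)\), and \(|\d g|_n\leq\rho\) almost everywhere. Since \(K\) is bounded for fixed \(n\),
mollification on \(M^N\) shows that \(g\in{\rm H}^{1,p}\) and that \(|\D g|\leq(1+\sqrt K)\rho\).
\fr}\end{remark}

\subsection{Differentiation of conditional expectations}
The stochastic calculus that we need is collected in the next lemma, which is proved in Appendix \ref{app:estimates}.

\begin{lemma}\label{lem:estimates}
There exists \(C_0>0\) such that the following hold for every \(q<\infty\):
\begin{itemize}
\item[\(\rm i)\)] \(\|\eps_i\|_q\leq C_q\tau\,\omega(t_i)\) and \(\|(K-C_0)^+\|_q\leq C_q\tau^{1/4}\). In particular, \(\|K\|_q\leq C_q\).
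\item[\(\rm ii)\)] For every smooth vector field \(V\) on \(M^N\), we have that
\[
\delta V\up-\delta_nV=\sum_{i=1}^N\la V_i,\xi_i^-\ra+\sum_{i=1}^N\la V_i,\xi_i^+\ra.
\]
Here the random vectors \(\xi_i^\pm\) do not depend on \(V\), and \(\xi_N^+=0\) in the free case. Conditionally on \((\gamma_{t_1},\ldots,\gamma_{t_N})\),
each of the two families \((\xi_i^-)_i\) and \((\xi_i^+)_i\) is independent and centred. Moreover,
\[
\sum_{i\leq N}\|\xi_i^-\|_q^2+\sum_{i<N}\|\xi_i^+\|_q^2+\tau\|\xi_N^+\|_q^2\leq C_q.
\]
\end{itemize}
\end{lemma}

The following estimate replaces the exact commutation that holds on the flat Wiener space. Its constants do not depend on \(n\).

\begin{proposition}\label{prop:commute}
Let \(r\in(1,2]\). Then there exists a function \(S\geq 0\) on \(M^N\), with \(\|S\|_q\leq C_{r,q}\) for every \(q<\infty\), such that
\[
\bigg|\int(\E_nG)\,\delta_nV\,\d\mm_n-\E[G\,\delta V\up]\bigg|\leq\int|V|_n\,S\,\big(\E_n|G-\E_nG|^r\big)^{1/r}\,\d\mm_n
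\]
for every \(G\in L^r\) and every smooth vector field \(V\) on \(M^N\).
\end{proposition}
\begin{proof}
By \eqref{eq:proj}, the left-hand side equals \(\big|\E\big[(G-\E_nG)(\delta V\up-\delta_nV)\big]\big|\).
Put \(\sigma_i^\pm\coloneqq(\E_n|\xi_i^\pm|^{r'})^{1/r'}\). We apply \eqref{eq:Burk}, under the conditional law, to the two sums in Lemma \ref{lem:estimates} ii).
We use \eqref{eq:sup} and, in the pinned case, the bound \(|V_N|\leq\sqrt\tau\,|V|_n\). This gives
\[
\big(\E_n|\delta V\up-\delta_nV|^{r'}\big)^{1/r'}\leq S\,|V|_n,\quad\text{ where }
S\coloneqq C_r\Big(\sum_{i\leq N}(\sigma_i^-)^2+\sum_{i<N}(\sigma_i^+)^2+\tau(\sigma_N^+)^2\Big)^{1/2}.
\]
For \(q\geq r'\) we have \(\|\sigma_i^\pm\|_q\leq\|\xi_i^\pm\|_q\). The triangle inequality in \(L^{q/2}\) thus gives \(\|S\|_q\leq C_{r,q}\).
The statement follows from the conditional H\"older inequality.
\end{proof}

As a first application, we recover the known fact that parallel transport can be approximated by cylinder functions (cf.\ \cite{CM}),
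and we show that its conditional means are regular.

\begin{corollary}\label{cor:frames}
It holds that \(\mathscr B\subseteq\DD\), and the two definitions of \(\D\) on \(\mathscr B\) agree. Moreover, the entries of \(T_i\) are continuous on \(M^N\),
belong to \(\DD\), and satisfy \(\|\D T_i\|_q\leq C_q\tau^{-1/4}\) for every \(q<\infty\).
\end{corollary}
\begin{proof}
Let \(G\in\mathscr B\). By \eqref{eq:ibp}, \eqref{eq:compare} and Proposition \ref{prop:commute} with \(r=2\), the function \(\E_nG\) satisfies the assumption
of Remark \ref{rmk:finite_dim} with
\[
\rho\coloneqq\E_n\big[(1+\sqrt K)|\D G|\big]+2\|G\|_\infty S.
\]
All moments of \(K\) and \(S\) are bounded uniformly in \(n\). Hence, for every \(q<\infty\), we get that \(\E_nG\in W^{1,q}(M^N)\) and
\begin{equation}\label{eq:cond_smooth}
\|\D\,\E_nG\|_q\leq C_q\big(\|\D G\|_{4q}+\|G\|_\infty\big).
\end{equation}
Since \(\E_nG\to G\) in \(L^q\), weak compactness gives \(G\in{\rm H}^{1,q}\) for all \(q\in(1,\infty)\). The two gradients agree, because both satisfy \eqref{eq:ibp}.
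Finally, we apply \eqref{eq:cond_smooth} to the entries of \(U_i\), and we use \eqref{eq:Du}, \eqref{eq:omega} and the Sobolev embedding on \(M^N\).
\end{proof}

\subsection{Cut-off functions}
The random factor \(1+\sqrt K\) in \eqref{eq:compare} is not bounded uniformly in \(n\). Estimating it by H\"older's inequality would lose integrability, and nothing
can be lost in the BV case. We therefore remove the paths on which it is large. Define
\[
A_k\coloneqq\sum_{i=1}^ku_i^*\eps_iu_{i-1}\quad\text{ for }k=0,\ldots,N.
\]

\begin{lemma}\label{lem:cutoff}
There exist sets \(\Omega_n\subseteq\X\) and functions \(\chi_n\in\DD\), with \(0\leq\chi_n\leq 1\), such that:
\begin{itemize}
\item[\(\rm i)\)] \(\chi_n\) and \(\D\chi_n\) vanish outside \(\Omega_n\).
\item[\(\rm ii)\)] \(\|1-\chi_n\|_q+\|\D\chi_n\|_q\to 0\) as \(n\to\infty\), for every \(q<\infty\).
\item[\(\rm iii)\)] On \(\Omega_n\) it holds that \(K\leq C\), \(\max_k|A_k|\leq C\tau^{1/8}\) and \(\max_i\E_n|\eps_i|^2\leq C\tau^{5/4}\).
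\end{itemize}
\end{lemma}
\begin{proof}
Since \(u_i^*=u_{i-1}^*U_i^*\), we can write
\[
u_i^*\eps_iu_{i-1}=u_{i-1}^*T_i^*\eps_iu_{i-1}+u_{i-1}^*\eps_i^*\eps_iu_{i-1}.
\]
The first terms on the right are martingale differences, by \eqref{eq:mart}. Lemma \ref{lem:estimates} i) and \eqref{eq:omega} give
\(\sum_i\|\eps_i\|_q^2\leq C_q\tau\) and \(\|\eps_i\|_q\leq C_q\tau^{3/4}\) for all \(q<\infty\). Hence \(\|A_k\|_q\leq C_q\sqrt\tau\), by \eqref{eq:Burk}. Let
\[
\Theta\coloneqq K-C_0+\tau^{-1/2}\sum_{k=1}^N|A_k|^4+\tau^{-10}\sum_{i=1}^N\big(\E_n|\eps_i|^2\big)^8,\qquad\Omega_n\coloneqq\{\Theta\leq 2\}.
\]
Property iii) is then clear. The last two terms of \(\Theta\) have \(L^q\) norms at most \(C_q\tau^{1/2}\) and \(C_q\tau\), respectively.
Thus \(\|\Theta^+\|_q\leq C_q\tau^{1/4}\), and so
\begin{equation}\label{eq:rare}
\mm(\{\Theta>1\})\leq C_q\tau^{q/4}\quad\text{ for every }q<\infty.
\end{equation}
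Note that \(\E_n|\eps_i|^2=d-|T_i|^2\). Therefore \(\Theta\) is a polynomial in the entries of the bounded matrices \(u_i\) and \(T_i\). Its degree is bounded, and
its coefficients and its number of terms are bounded by a fixed power of \(n\). By \eqref{eq:Du} and Corollary \ref{cor:frames}, we have \(\Theta\in\DD\) and
\(\|\D\Theta\|_q\leq C_qn^{C}\), where the exponent does not depend on \(q\).

Now take a smooth \(\eta\colon\R\to[0,1]\) with \(\eta=1\) on \((-\infty,1]\) and \(\eta=0\) on \([2,\infty)\), and set \(\chi_n\coloneqq\eta(\Theta)\).
Then i) holds. Moreover, \(\|\D\chi_n\|_q\leq C\|\D\Theta\|_{2q}\,\mm(\{\Theta>1\})^{1/(2q)}\), so ii) follows from \eqref{eq:rare}.
\end{proof}

For the BV case we need a sharper form of \eqref{eq:compare} and \eqref{eq:dual} on \(\Omega_n\). Let
\[
\mathscr V\coloneqq{\rm span}\{Gh\;|\;G\in\DD\cap L^\infty,\,h\in\HH_{\rm pl}\}.
\]
We define \(\delta\) on \(\mathscr V\) by \eqref{eq:def_delta}. By approximation, \eqref{eq:ibp} holds for \(Z\in\mathscr V\), so that \(\delta Z\) depends only on \(Z\).
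We also have \(\delta(GZ)=G\,\delta Z-\la\D G,Z\ra\) for every \(G\in\DD\cap L^\infty\).

\begin{lemma}\label{lem:sharp}
The following hold:
\begin{itemize}
\item[\(\rm i)\)] Let \(V\) be a smooth vector field on \(M^N\) with \(|V|_n\leq 1\). Then \(V\up=Z-Y\), where \(Z,Y\in\mathscr V\) satisfy \(|Z|\leq 1\) and
\[
|Y|\leq C,\qquad\sup_{t\in[0,1]}|Y_t|\leq C\tau^{1/8}\quad\text{ on }\Omega_n.
\]
\item[\(\rm ii)\)] For every \(g\in C^\infty(M^N)\) we have \(\E_n\big[\chi_n|\D g|\big]\leq(1+C\tau^{1/8})|\d g|_n\).
\end{itemize}
\end{lemma}
\begin{proof}
Given a tangent vector \(V\), we write \(v_i\coloneqq u_i^*V_i\). Thus \(\sum_i|v_i-v_{i-1}|\leq|V\up|\).

i) Let \(\hat Y\in\HH_0\) be linear on each \([t_{i-1},t_i]\), with increment \(u_i^*\eps_iV_{i-1}\) for \(i\leq N\), and constant on \([t_N,1]\).
For \(i\leq N\), the increment of \(V\up+\hat Y\) is \(u_i^*(V_i-T_iV_{i-1})\). Hence \(|V\up+\hat Y|=|V|_n\).
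We set \(Y\coloneqq\pi\hat Y\) and \(Z\coloneqq V\up+Y=\pi(V\up+\hat Y)\). These fields belong to \(\mathscr V\) by Corollary \ref{cor:frames}.
We have \(|Z|\leq 1\), and \(|Y|\leq\sqrt K\) by \eqref{eq:sup}. Summation by parts gives
\[
\hat Y_{t_k}=\sum_{i\leq k}(A_i-A_{i-1})v_{i-1}=A_kv_k-\sum_{i\leq k}A_i(v_i-v_{i-1}).
\]
Therefore \(\sup_t|Y_t|\leq 2\sup_t|\hat Y_t|\leq 4\max_k|A_k|\,|V\up|\). We conclude by \eqref{eq:compare} and Lemma \ref{lem:cutoff} iii).

ii) We represent \(\d g\) by means of the scalar product that induces \(|\cdot|_n\). This gives vectors \(y_1,\ldots,y_N,y_*\), which are functions on \(M^N\), such that
\[
\d g(V)=\sum_{i=1}^N\la y_i,V_i-T_iV_{i-1}\ra+\kappa\la y_*,V_N\ra,\qquad\tau\sum_{i=1}^N|y_i|^2+\kappa\tau|y_*|^2=|\d g|_n^2.
\]
We substitute \(T_i=U_i-\eps_i\) and put \(B_j\coloneqq\sum_{i>j}u_{i-1}^*\eps_i^*y_i\). Then
\[
\d g(V)\leq|\d g|_n|V\up|+\sum_{i=1}^N\la u_{i-1}^*\eps_i^*y_i,v_{i-1}\ra=|\d g|_n|V\up|+\sum_{j=1}^N\la B_j,v_j-v_{j-1}\ra.
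\]
By \eqref{eq:dual}, it follows that \(|\D g|\leq|\d g|_n+\big(\tau\sum_j|B_j|^2\big)^{1/2}\). The terms of \(B_j\) are conditionally orthogonal by \eqref{eq:mart}, so
\[
\E_n|B_j|^2\leq\max_i\E_n|\eps_i|^2\sum_i|y_i|^2\leq\tau^{-1}\max_i\E_n|\eps_i|^2\,|\d g|_n^2.
\]
This proves ii) at the points of \(M^N\) where \(\max_i\E_n|\eps_i|^2\) obeys the bound in Lemma \ref{lem:cutoff} iii). At the other points, \(\chi_n\) vanishes.
\end{proof}

\section{Equivalence results}
We first show that the test fields in Definitions \ref{def:W} and \ref{def:BVW} can be replaced by the elements of \(\mathscr V\).

\begin{lemma}\label{lem:extend}
Let \(f\in L^{1+}\) and \(Z\in\mathscr V\). Then the following hold:
\begin{itemize}
\item[\(\rm i)\)] If \(f\) has a weak gradient, then \(\E[f\,\delta Z]=\E\la\nabla f,Z\ra\).
\item[\(\rm ii)\)] If \(f\in{\rm BV}_{\rm W}\), then \(|\E[f\,\delta Z]|\leq\VW{f}\,\|Z\|_\infty\).
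\end{itemize}
\end{lemma}
\begin{proof}
Fix \(s\in(1,\infty)\) with \(f\in L^s\), and put \(q\coloneqq 2s'\).

i) By \eqref{eq:change} and Corollary \ref{cor:frames}, we may assume that \(Z=G\,\D F\), with \(G\in\DD\cap L^\infty\) and \(F\in\mathscr A\).
Take \(G_k\in\mathscr A\) converging to \(G\) in \({\rm H}^{1,q}\) and almost everywhere. After a truncation, we may assume that they are uniformly bounded.
Then \(\delta(G_k\D F)=G_k\,\delta\D F-\la\D G_k,\D F\ra\) converges to \(\delta Z\) in \(L^{s'}\). We can thus pass to the limit in \eqref{eq:weak}.

ii) We may assume that \(|Z|\leq 1\). The field \(Z\) takes values in a finite-dimensional space \(E\subseteq\HH_{\rm pl}\).
Take \(E\)-valued fields \(Z_k\in\mathscr V_{\rm cyl}\) whose coefficients converge in \({\rm H}^{1,q}\) to those of \(Z\). Given \(\lambda>1\), choose a smooth map
\(\Phi\colon E\to E\) with bounded derivatives, with \(|\Phi|\leq\lambda\), and equal to the identity near the closed unit ball.
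Then \(\Phi(Z_k)\in\mathscr V_{\rm cyl}\), and its coefficients converge in \({\rm H}^{1,q}\) to those of \(Z\). Hence \(\delta\Phi(Z_k)\to\delta Z\) in \(L^{s'}\), and
\(|\E[f\,\delta Z]|\leq\lambda\VW{f}\). Let \(\lambda\searrow 1\).
\end{proof}

\begin{proposition}\label{prop:approx}
Let \(s\in(1,\infty)\) and \(f\in L^s\). Define \(g_n\coloneqq\E_n[\chi_nf]\). Then \(g_n\to f\) in \(L^s\). Moreover, there exist functions \(R_n\geq 0\) on \(M^N\),
with \(\|R_n\|_p\to 0\) for every \(p\in[1,s)\), such that
\begin{equation}\label{eq:approx}
\bigg|\int g_n\,\delta_nV\,\d\mm_n-\E\big[f\,\delta(\chi_nV\up)\big]\bigg|\leq\int|V|_n\,R_n\,\d\mm_n
\end{equation}
for every smooth vector field \(V\) on \(M^N\).
\end{proposition}
\begin{proof}
We have \(\chi_nf\to f\) in \(L^s\) by Lemma \ref{lem:cutoff} ii), and hence \(g_n\to f\) in \(L^s\). Next,
\[
\chi_nf\,\delta V\up=f\,\delta(\chi_nV\up)+f\la\D\chi_n,V\up\ra,
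\]
and \(|V\up|\leq C|V|_n\) on \(\Omega_n\). Proposition \ref{prop:commute}, with \(G\coloneqq\chi_nf\) and \(r\coloneqq\min\{s,2\}\), gives \eqref{eq:approx} with
\[
R_n\coloneqq S\big(\E_n|\chi_nf-g_n|^r\big)^{1/r}+C\,\E_n\big[|f||\D\chi_n|\big].
\]
If \(\frac1p=\frac1s+\frac1q\), then \(\|R_n\|_p\leq\|S\|_q\|\chi_nf-g_n\|_s+C\|f\|_s\|\D\chi_n\|_q\), which tends to \(0\).
\end{proof}

\begin{theorem}\label{thm:Sobolev}
Let \(M\) be a compact Riemannian manifold, and let \(\mm\) be the free or the pinned Wiener measure. Then it holds that
\[
{\rm H}^{1,p}={\rm W}^{1,p}\quad\text{ for every }p\in(1,\infty),\qquad{\rm H}^{1,1}\cap L^{1+}={\rm W}^{1,1}.
\]
Moreover, \(\D f=\nabla f\) for every \(f\) in these spaces.
\end{theorem}
\begin{proof}
By Remark \ref{rmk:easy}, it suffices to show that \({\rm W}^{1,p}\subseteq{\rm H}^{1,p}\) for every \(p\in[1,\infty)\).

First, let \(f\in{\rm W}^{1,p}\cap L^s\) for some \(s\in(p,\infty)\). This covers the case \(p=1\). Lemma \ref{lem:extend} i) gives
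\[
\big|\E[f\,\delta(\chi_nV\up)]\big|\leq C\,\E\big[|\nabla f|\,|V|_n\big].
\]
By \eqref{eq:approx} and Remark \ref{rmk:finite_dim}, we deduce that \(g_n\in W^{1,p}(M^N)\) and \(|\d g_n|_n\leq C\,\E_n|\nabla f|+R_n\).
Let \(f_n\coloneqq\chi_ng_n\). Mollifications of \(g_n\) converge both in \(W^{1,p}(M^N)\) and in \(L^s\), so \(f_n\in{\rm H}^{1,p}\) and the Leibniz rule holds.
Since \(K\leq C\) on \(\Omega_n\), we get
\[
|\D f_n|\leq C\,\E_n|\nabla f|+CR_n+|g_n||\D\chi_n|.
\]
The first term on the right converges in \(L^p\), and the other two tend to \(0\) in \(L^p\). Hence \((\D f_n)_n\) is relatively weakly compact in
\(L^p(\mm;\HH)\); for \(p=1\), this is the Dunford--Pettis theorem for Hilbert-valued functions. We have \(f_n\to f\) in \(L^p\), and the graph of \(\D\) is weakly closed.
Thus \(f\in{\rm H}^{1,p}\).

Now let \(p>1\) and \(f\in{\rm W}^{1,p}\). Then \(f\in{\rm W}^{1,1}\), so \(f\in{\rm H}^{1,1}\) by the first part. By Remark \ref{rmk:easy}, the bounded function
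\(\psi_j(f)\) has weak gradient \(\psi_j'(f)\nabla f\in L^p(\mm;\HH)\). The first part then gives \(\psi_j(f)\in{\rm H}^{1,p}\). Letting \(j\to\infty\),
we conclude that \(f\in{\rm H}^{1,p}\).
\end{proof}

In the BV case there is no weak compactness in \(L^1\), and the constant \(C\) above has to be replaced by \(1\). The next lemma allows us to discard
the field \(Y\) of Lemma \ref{lem:sharp}, even though its norm is not small.

\begin{lemma}\label{lem:tight}
Let \(f\in{\rm BV}_{\rm W}\) and \(\lambda\in(0,1)\). Then there exists \(c=c(f,\lambda)<\infty\) such that
\[
|\E[f\,\delta Y]|\leq\lambda\big(1+\VW{f}\big)\|Y\|_\infty+c\,\Big\|\sup_{t\in[0,1]}|Y_t|\Big\|_\infty\quad\text{ for every }Y\in\mathscr V.
\]
\end{lemma}
\begin{proof}
Write \(w\coloneqq\VW{f}\). Choose \(Z_0\in\mathscr V_{\rm cyl}\) with \(|Z_0|\leq 1\) and \(\E[f\,\delta Z_0]\geq w-\lambda^2\).
It takes values in a finite-dimensional space \(E\subseteq\HH_{\rm pl}\). If \(Z\in\mathscr V\) takes values in \(E^\perp\) and \(|Z|\leq 1\), then
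\(|Z_0\pm\lambda Z|\leq\sqrt{1+\lambda^2}\). Lemma \ref{lem:extend} ii) gives
\[
w-\lambda^2\pm\lambda\,\E[f\,\delta Z]\leq w(1+\lambda^2),
\]
so that \(|\E[f\,\delta Z]|\leq\lambda(1+w)\). Let \(\pi_E\) be the orthogonal projection onto \(E\). We apply this bound, by homogeneity, to \(Y-\pi_EY\in\mathscr V\).
The elements of \(E\) are piecewise linear, so there is a constant \(c_E\) such that \(|\pi_Eh|\leq c_E\sup_t|h_t|\) for every \(h\in\HH\).
Applying Lemma \ref{lem:extend} ii) to \(\pi_EY\), we obtain the statement with \(c\coloneqq c_Ew\).
\end{proof}

\begin{theorem}\label{thm:BV}
Let \(M\) be a compact Riemannian manifold, and let \(\mm\) be the free or the pinned Wiener measure. Then \({\rm BV}_{\rm H}\cap L^{1+}={\rm BV}_{\rm W}\) and
\[
\VH{f}=\VW{f}\quad\text{ for every }f\in L^{1+}.
\]
Moreover, \(\VH{f}=\lim_{j\to\infty}\VW{\psi_j(f)}\) for every \(f\in L^1\).
\end{theorem}
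\begin{proof}
Let \(f\in L^s\), with \(s\in(1,\infty)\), and assume that \(w\coloneqq\VW{f}<+\infty\). By Remark \ref{rmk:easy}, we only have to prove that \(\VH{f}\leq w\).
With \(g_n\) as in Proposition \ref{prop:approx}, put
\[
w_n\coloneqq\sup\bigg\{\int g_n\,\delta_nV\,\d\mm_n\;\bigg|\;V\text{ smooth, }|V|_n\leq 1\bigg\}.
\]
Given such a field \(V\), we write \(V\up=Z-Y\) as in Lemma \ref{lem:sharp} i). We apply Lemma \ref{lem:extend} ii) to \(\chi_nZ\) and Lemma \ref{lem:tight} to \(\chi_nY\).
Together with \eqref{eq:approx}, this gives
\[
w_n\leq w+C\lambda(1+w)+C\,c(f,\lambda)\,\tau^{1/8}+\|R_n\|_1\quad\text{ for every }\lambda\in(0,1).
\]
Letting first \(n\to\infty\) and then \(\lambda\to 0\), we obtain that \(\limsup_nw_n\leq w\).

The number \(w_n\) is the total variation of \(g_n\) on the compact manifold \(M^N\), with respect to the smooth positive measure \(\mm_n\) and the metric \(|\cdot|_n\).
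This metric is continuous by Corollary \ref{cor:frames}, hence it can be approximated uniformly by smooth metrics. The classical approximation theorem
for BV functions thus provides \(\hat g_n\in C^\infty(M^N)\) such that
\[
\|\hat g_n-g_n\|_s\leq\tau,\qquad\int|\d\hat g_n|_n\,\d\mm_n\leq w_n+\tau.
\]
The functions \(f_n\coloneqq\chi_n\hat g_n\) belong to \(\DD\) and converge to \(f\) in \(L^s\). By Lemma \ref{lem:sharp} ii),
\[
\E|\D f_n|\leq(1+C\tau^{1/8})(w_n+\tau)+\|\hat g_n\|_s\|\D\chi_n\|_{s'}.
\]
Hence \(\limsup_n\E|\D f_n|\leq w\). Each \(f_n\) is a limit in \({\rm H}^{1,1}\) of cylinder functions, so \(\VH{f}\leq w\).

Finally, let \(f\in L^1\). The lower semicontinuity of \(\VH{\,\cdot\,}\) and the first part give \(\VH{f}\leq\liminf_j\VW{\psi_j(f)}\).
The opposite bound is \eqref{eq:easy}.
\end{proof}

We conclude with two consequences of Theorem \ref{thm:Sobolev}. The deduction of the first one is known \cite{Tak,Ebe}; we include it for completeness.

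\begin{corollary}[Markov uniqueness]\label{cor:Markov}
Let \(M\) be a compact Riemannian manifold, and let \(\mm\) be the free or the pinned Wiener measure. Then \(({\rm L},\mathscr A)\) has exactly one
self-adjoint extension in \(L^2(\mm)\) that generates a sub-Markovian semigroup. It is the generator of the Dirichlet form \(\E|\D f|^2\) with domain \({\rm H}^{1,2}\).
\end{corollary}
\begin{proof}
That generator is such an extension, by the chain rule and \eqref{eq:ibp}. Consider any other one, with semigroup \((P_t)_t\) and quadratic form \(\mathcal E\).
Since \({\rm L}1=0\), we have \(P_t1=1\). Hence there are symmetric probability measures \(\sigma_t\) on \(\X\times\X\) such that
\(\int F(x)G(y)\,\d\sigma_t(x,y)=\E[F\,P_tG]\). Let \(f\) be in the domain of \(\mathcal E\), and let \(Z=\sum_aG_a\D F_a\in\mathscr V_\nabla\). Define
\[
\Phi(x,y)\coloneqq\frac12\sum_a\big(G_a(x)+G_a(y)\big)\big(F_a(y)-F_a(x)\big).
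\]
Recall that \((P_tF-F)/t\to{\rm L}F\) in \(L^2\) as \(t\searrow 0\), for every \(F\in\mathscr A\). Since \(\Phi\) is antisymmetric, \eqref{eq:L} gives
\[
\frac1{2t}\int(f(y)-f(x))\Phi\,\d\sigma_t=-\frac1t\int f(x)\Phi\,\d\sigma_t\to
-\frac12\sum_a\E\big[f\big(G_a{\rm L}F_a+{\rm L}(G_aF_a)-F_a{\rm L}G_a\big)\big]=\E[f\,\delta Z].
\]
The function \(\Phi\) lies in \(\mathscr A\otimes\mathscr A\) and vanishes on the diagonal, where its gradient in the second variable is \(Z\). Hence \eqref{eq:L} also gives
\(\frac1{2t}\int\Phi^2\,\d\sigma_t\to\|Z\|_2^2\). Finally, \(\frac1{2t}\int(f(y)-f(x))^2\,\d\sigma_t\leq\mathcal E(f)\) by the spectral theorem.
The Cauchy--Schwarz inequality yields \(|\E[f\,\delta Z]|\leq\mathcal E(f)^{1/2}\|Z\|_2\).

By the Riesz theorem, \(f\in{\rm W}^{1,2}\), and so \(f\in{\rm H}^{1,2}\) by Theorem \ref{thm:Sobolev}. On the other hand, \(\mathcal E\) is closed and
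\(\mathcal E(F)=\E|\D F|^2\) for \(F\in\mathscr A\). Thus \(\mathcal E\) extends the form \(\E|\D f|^2\) on \({\rm H}^{1,2}\), and the two forms coincide.
\end{proof}

\begin{corollary}\label{cor:fields}
Let \(q\in(1,\infty)\). Assume that \(Z\in L^q(\mm;\HH)\) and \(z\in L^q\) satisfy \(\E\la\D F,Z\ra=\E[Fz]\) for every \(F\in\mathscr A\).
Then there exist \(Z_k\in\mathscr V_\nabla\) such that \(Z_k\to Z\) and \(\delta Z_k\to z\) in \(L^q\).
\end{corollary}
\begin{proof}
Suppose that \((g,-f)\in L^{q'}(\mm;\HH)\times L^{q'}\) annihilates the pairs \((Y,\delta Y)\), for \(Y\in\mathscr V_\nabla\). Then \(f\in{\rm W}^{1,q'}\) and \(g=\nabla f\).
By Theorem \ref{thm:Sobolev}, \((g,-f)\) is a limit of pairs \((\D F,-F)\) with \(F\in\mathscr A\), so it annihilates \((Z,z)\). The Hahn--Banach theorem gives the statement.
\end{proof}

\appendix
\section{The short-time estimates}\label{app:estimates}
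Here we prove Lemma \ref{lem:estimates}. We first work under \(\ww\), on an interval \([s,t]\) with \(t-s\leq\tau\). We write \(O(\tau^\alpha)\) for a random
quantity whose conditional \(L^q(\ww)\) norm given \(\mathcal F_s\) is at most \(C_q\tau^\alpha\), for every \(q<\infty\). By H\"older's inequality, the exponents add
under products.

\begin{lemma}\label{lem:Taylor}
Put \(\Pi_s\coloneqq\Pi(\gamma_s)\) and \(\Pi_t\coloneqq\Pi(\gamma_t)\). Then it holds that
\begin{subequations}\begin{align}
\label{eq:T1}u_tu_s^*&=\Pi_t\Pi_s+O(\tau),\\
\label{eq:T2}u_s(b_t-b_s)&=\Pi_s(\gamma_t-\gamma_s)+O(\tau^{3/2}),\\
\label{eq:T3}u_t(b_t-b_s)&=\Pi_t\Pi_s(\gamma_t-\gamma_s)+O(\tau^{3/2}).
\end{align}\end{subequations}
\end{lemma}
\begin{proof}
The horizontal lift solves \(\d\gamma=u\circ\d b\) and \(\d u=\sum_aJ_a\circ\d b^a\), where \(J_a\coloneqq\d\Pi(\gamma)[ue_a]\,u\).
Differentiating \(\Pi^2=\Pi\), we see that \(\Pi(\gamma)J_a=0\). In It\^o form,
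\[
\d\gamma_r=u_r\,\d b_r+\nu_r\,\d r,\qquad\d u_r=\sum_aJ_{a,r}\,\d b_r^a+J_{0,r}\,\d r,
\]
where all the coefficients are bounded and \(\nu\coloneqq\frac12\sum_aJ_ae_a\) satisfies \(\Pi(\gamma)\nu=0\). In particular, \(\Pi_s-\Pi_r=O(\tau^{1/2})\) for \(r\in[s,t]\).
The Burkholder--Davis--Gundy inequality gives
\[
\Pi_su_t-u_s=\sum_a\int_s^t(\Pi_s-\Pi_r)J_{a,r}\,\d b_r^a+\int_s^t\Pi_sJ_{0,r}\,\d r=O(\tau).
\]
Transposing and multiplying on the left by \(u_t\), we get \eqref{eq:T1}. Next,
\[
\Pi_s(\gamma_t-\gamma_s)-u_s(b_t-b_s)=\int_s^t(\Pi_su_r-u_s)\,\d b_r+\int_s^t(\Pi_s-\Pi_r)\nu_r\,\d r=O(\tau^{3/2}),
\]
which is \eqref{eq:T2}. The product of \eqref{eq:T1} and \eqref{eq:T2} is \eqref{eq:T3}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:estimates}]
i) Let \(\hat\eps_i\coloneqq U_i-\Pi(\gamma_{t_i})\Pi(\gamma_{t_{i-1}})\), so that \(\eps_i=\hat\eps_i-\E_n\hat\eps_i\). By \eqref{eq:T1} and \eqref{eq:transfer}, we have
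\(\|\hat\eps_i\|_q\leq C_q\tau\,\omega(t_i)\). This gives the first bound.

Let \(\hat K\coloneqq\tau^{-1}\sum_{i=1}^N|\hat\eps_i|^2\). Under \(\ww\), its \(i\)-th term is \(\mathcal F_{t_i}\)-measurable, and it is \(O(\tau)\) given \(\mathcal F_{t_{i-1}}\).
The sum of the conditional means of these terms is thus bounded by a constant, which we call \(C_0/4\). By \eqref{eq:Burk}, the remaining martingale has
\(L^q(\ww)\) norm at most \(C_q\sqrt\tau\). Hence \eqref{eq:transfer} and \eqref{eq:omega} give \(\|(\hat K-C_0/4)^+\|_q\leq C_q\tau^{1/4}\).
Since \(K\leq 2\hat K+2\E_n\hat K\), the second bound follows.

ii) We have \(V\up=\sum_{i,a}\la V_i,u_ie_a\ra\,\phi_ie_a\). Among the points \(\gamma_{t_1},\ldots,\gamma_{t_N}\), the direction \(\phi_ie_a\) moves only \(\gamma_{t_i}\),
with velocity \(u_ie_a\). Denoting by \({\rm div}_i\) the Riemannian divergence in the \(i\)-th variable, we therefore have
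\[
\sum_a\D_{\phi_ie_a}\la V_i,u_ie_a\ra={\rm div}_iV_i+\Big\la V_i,u_i\sum_aQ_{t_i}(\phi_ie_a)e_a\Big\ra
={\rm div}_iV_i+\Big\la V_i,u_i\int_{t_{i-1}}^{t_i}\phi_i\,\Ric\circ\d b\Big\ra.
\]
By \eqref{eq:def_delta}, it follows that
\begin{equation}\label{eq:div_lift}
\delta V\up=-\sum_{i=1}^N{\rm div}_iV_i+\sum_{i=1}^N\la V_i,\zeta_i^-+\zeta_i^+\ra,
\end{equation}
where
\[\begin{split}
\zeta_i^-&\coloneqq u_i\bigg(\frac{b_{t_i}-b_{t_{i-1}}}\tau+\frac12\int_{t_{i-1}}^{t_i}\phi_i\,\Ric\,\d b-\int_{t_{i-1}}^{t_i}\phi_i\,\Ric\circ\d b\bigg),\\
\zeta_i^+&\coloneqq u_i\bigg(-\frac{b_{t_{i+1}}-b_{t_i}}\tau+\frac12\int_{t_i}^{t_{i+1}}\phi_i\,\Ric\,\d b\bigg),
\end{split}\]
except that \(\zeta_N^+\coloneqq 0\) in the free case. These vectors do not change if the frame at the beginning of the relevant interval is rotated.
Thus \(\zeta_i^-\) depends only on \(\gamma|_{[t_{i-1},t_i]}\), and \(\zeta_i^+\) only on \(\gamma|_{[t_i,t_{i+1}]}\). Put \(\xi_i^\pm\coloneqq\zeta_i^\pm-\E_n\zeta_i^\pm\).
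The two families are then conditionally independent and centred in the sense of the statement. The formula for \(\delta V\up-\delta_nV\) follows from \eqref{eq:div_lift} and \eqref{eq:proj}.

Under \(\ww\), the integrals of the Ricci tensor are \(O(\tau^{1/2})\). By \eqref{eq:T2} and \eqref{eq:T3}, the vectors \(\zeta_i^-\) for \(i\leq N\), and \(\zeta_i^+\) for \(i<N\),
differ from functions of \((\gamma_{t_1},\ldots,\gamma_{t_N})\) by \(O(\tau^{1/2})\). Such functions disappear when we subtract the conditional mean. Hence \eqref{eq:transfer} gives
\[
\|\xi_i^-\|_q\leq C_q\sqrt\tau\,\omega(t_i)\quad\text{ for }i\leq N,\qquad\|\xi_i^+\|_q\leq C_q\sqrt\tau\,\omega(t_{i+1})\quad\text{ for }i<N.
\]
The sums of the squares are bounded by \eqref{eq:omega}. It remains to consider \(\xi_N^+\) in the pinned case. By \eqref{eq:drift}, the integral over \([1-\tau,1]\)
of a bounded adapted process against \(\d b\) has \(L^q\) norm at most \(C_q\sqrt\tau\). Thus \(\|\xi_N^+\|_q\leq 2\|\zeta_N^+\|_q\leq C_q\tau^{-1/2}\), which completes the proof.
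\end{proof}

\end{document}
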